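\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Euler equations beyond shocks at fixed rates]{Euler equations beyond shocks for lattice gases with many conservation laws and fixed rates}
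\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional exclusion processes on $n$ interacting lanes, which may slide past each other, in the hyperbolic scaling. The rates are fixed: no stirring is accelerated, and attractiveness is not assumed. We prove that the limiting currents always obey a family of non-convex constraints, coming from a maximum principle for the height function. For an open class of models, with $n$ arbitrary, these constraints rule out mesoscopic oscillations. The empirical densities are then strongly compact, for all times and all initial data, and every limit point is an entropy solution of the Euler equations. The class contains systems which are neither of Temple type nor, when $n\geq3$, rich. For these systems we obtain in particular global entropy solutions for arbitrary measurable initial data with values in $[0,1]^n$.
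\end{abstract}

\maketitle

\section{Introduction}

On space and time scales of the same large order $N$, a conservative particle system with a drift should follow a hyperbolic system of conservation laws. Solutions of such systems develop shocks. To continue the derivation past the first shock, one has to show that the density of particles does not oscillate on any scale between $1$ and $N$. This is the \emph{two-block estimate}. In the diffusive scaling it is a consequence of the bound on the entropy production \cite{GPV,KL}. In the hyperbolic scaling, that bound excludes oscillations only up to the scale $\sqrt N$.

For \emph{attractive} dynamics with one conserved quantity, Rezakhanlou \cite{Rez} overcame this difficulty by coupling. His approach was extended to defects and reservoirs by Landim \cite{Lan} and Bahadoran \cite{Bah}, and to zero-range processes with destruction of particles by Erignoux, Simon and Zhao \cite{ESZ}. The introduction of \cite{ESZ} singles out the removal of attractiveness as the next step, and describes the drawbacks of the two available tools. The relative entropy method of Yau \cite{Yau} needs a smooth solution. The stochastic compensated compactness of Fritz \cite{Fri04} does pass through shocks, but only after a stirring of diverging intensity has been added, so that the model changes with $N$.

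The question is most pressing with several conserved quantities, where the coupling method is in general unavailable. T\'oth and Valk\'o \cite{TV} derived the Euler equations of a large class of such models in the smooth regime. Beyond shocks, the closest result to ours is that of Fritz and T\'oth \cite{FT}. They consider a two-component gas with stirring at a rate much larger than $\sqrt N$, and prove that all limit points are entropy solutions of the Leroux system. Other systems of two equations are treated in \cite{BFN,Fri11,MO}, again with a diverging microscopic viscosity.

With three or more conservation laws there is a second obstacle, of an analytic nature. Compensated compactness needs large families of entropies, whereas the system of a lattice gas has in general no entropy besides the thermodynamic one. Accordingly, global weak solutions are known for data of small variation \cite{Gli,BB}, while the large data theory relies on special structure, such as that of Temple or rich systems; see \cite{DiP,Ser}, and \cite{HJ,BS} for recent results. A particle system of Temple type is analysed at the level of its Euler equations in \cite{SZ}.

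In this article we deal with both obstacles for \emph{multi-lane exclusion processes}, a class which includes two-channel models of the kind studied in \cite{PS}. Particles live on $n$ copies of a discrete circle, and move in two ways:
\begin{itemize}
\item (\emph{jumps}) a particle jumps to an empty neighbouring site of its lane, at a rate depending on the nearby configuration of all the lanes;
\item (\emph{sliding}) once per unit of time, lane $i$ is translated by $a_i$ sites, as in the free flight of a lattice gas automaton. The choice $a_i=0$ is allowed.
\end{itemize}
The Bernoulli measures are assumed to be invariant, and none of the parameters depends on $N$. Let $f$ be the equilibrium flux. We prove three results.
\begin{enumerate}[(i)]
\item For \emph{every} such model, and every $\ell\in\R^n$, the limiting density $\rho$ and current $J$ satisfy
\[
\ell\cdot J\;\geq\;\min\{\ell\cdot f(u):\ \ell\cdot u=\ell\cdot\rho\}
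\]
almost everywhere (Theorem \ref{thm:constraint}).
\item Under an algebraic condition on $f$, which we call \emph{rigidity}, the two-block estimate holds and every limit point is an entropy solution, for all times and all initial data (Theorem \ref{thm:hydro}).
\item For every $n\geq2$, rigidity holds on a non-empty open set of models. It contains systems in which any two waves generate waves of all the remaining families (Theorem \ref{thm:class}).
\end{enumerate}
To our knowledge, no Euler equations for a genuinely coupled system had been derived beyond shocks without artificial viscosity. The existence of solutions with large data (Corollary \ref{cor:pde}) also appears to be new for these systems.

The proof of (i) is short. The height function $H$ of the particle system solves $\partial_tH+f(\partial_xH)=0$ up to a one-block error. Follow backward in time a path which climbs the scalar function $\ell\cdot H-\xi x$ as fast as it can. Along this path, the only relevant densities are those with $\ell\cdot u=\xi$. Hence, if (i) fails in a macroscopic box, the one-block estimate fails along a whole path across that box. This has an entropic cost proportional to the side of the box. Since a region of positive area contains $r^{-2}$ boxes of side $rN$, the total cost would be of order $N/r$, while only $O(N)$ is available.

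The argument combines two classical ideas: the superexponential one-block estimate of Kipnis, Olla and Varadhan \cite{KOV}, and the comparison arguments for Hamilton--Jacobi equations of \cite{BaS}, which were used for monotone growth models in \cite{Rez02}. Here the dynamics is not monotone, and we apply a one-sided comparison to linear combinations of the heights of a system. The entropy inequality is obtained from the entropy of marginals, in the spirit of \cite{Kos,Var}.

Let us say what is not proved. As in \cite{FT}, convergence after the shocks is along subsequences, because we have no uniqueness theorem for the solutions obtained. We establish the entropy inequality for the thermodynamic entropy only. Rigidity is a real restriction: it fails for the $p$-system, and our examples with $n\geq2$ use sliding to keep the characteristic speeds apart. Finally, we work in the bulk, and do not include the destruction mechanism of \cite{ESZ}.

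Section \ref{sec:model} contains the definitions and the statements. In Section \ref{sec:prelim} we prove the one-block estimate along paths, from which Theorems \ref{thm:constraint} and \ref{thm:hydro} are deduced in Section \ref{sec:proof}. Section \ref{sec:class} is devoted to the rigid examples, and Appendix \ref{app} describes the fluxes that can occur.

\section{Definitions, notations, and results}\label{sec:model}

\subsection{Multi-lane exclusion processes}
Fix $n\geq1$, and let $\T_N=\Z/N\Z$, $\T=\R/\Z$ and $\U=[0,1]^n$. We write $|\cdot|$ for the $\ell^1$ norm on $\R^n$. A configuration is an element $\eta$ of $\Omega_N=(\{0,1\}^n)^{\T_N}$, where $\eta_x^i=1$ means that site $x$ of lane $i$ is occupied. We extend $\eta$ periodically to $\Z$, and set $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xF=F\circ\tau_x$.

For each lane $i$, we are given an integer $a_i$ and two strictly positive local functions $p_i,q_i$ which do not depend on $\eta_0^i,\eta_1^i$. For $\alpha=(x,i)$, let $\eta^\alpha$ be obtained from $\eta$ by exchanging $\eta^i_x$ and $\eta^i_{x+1}$, and put
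\[
c_\alpha=\eta_x^i(1-\eta_{x+1}^i)\,\tau_xp_i+\eta_{x+1}^i(1-\eta_x^i)\,\tau_xq_i,\qquad
L_NF(\eta)=\sum_\alpha c_\alpha(\eta)\{F(\eta^\alpha)-F(\eta)\}.
\]
The process $\eta(t)$ is right-continuous. It has generator $L_N$ between integer times, and at each time $k=1,2,\dots$ the lanes slide:
\[
\eta^i_x(k)=\eta^i_{x-a_i}(k-).
\]
Its law and expectation, for an initial distribution $\mu$, are denoted by $\PP_\mu$ and $\E_\mu$.

The \emph{height function} $H(t,x)\in\Z^n$, $x\in\Z$, is defined by $H(0,0)=0$, by
\[
H(t,x)-H(t,x-1)=\eta_x(t),
\]
and by the following rules. The component $H^i(t,x)$ decreases, resp.\ increases, by one when a particle of lane $i$ jumps across $(x,x+1)$ to the right, resp.\ to the left. At the sliding times, $H^i(k,x)=H^i(k-,x-a_i)$. For an integer $w\geq 1$ we set
\[
\eta^w_x=\frac1w\sum_{y=x}^{x+w-1}\eta_y,\qquad H^w(t,x)=\frac1w\sum_{y=x}^{x+w-1}H(t,y),
\]
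so that $H^w(t,x)-H^w(t,x-1)=\eta^w_x(t)$.

\subsection{Invariant measures}
Let $b_i=p_i-q_i$. For $\alpha=(x,i)$ one has
\begin{equation}\label{eq:div}
c_\alpha(\eta^\alpha)-c_\alpha(\eta)=(\eta^i_{x+1}-\eta^i_x)\,\tau_xb_i(\eta).
\end{equation}
Throughout the article we assume that there is a local function $A$ such that
\begin{equation}\label{H}\tag{H}
\sum_{i=1}^n(\eta_1^i-\eta_0^i)\,b_i=\tau_1A-A.
\end{equation}
Then \eqref{eq:div} sums to zero over $\alpha$. Hence, for each $u\in\U$, the Bernoulli product measure $\nu_u$ with density $u_i$ on lane $i$ is invariant. We write $\nu$ for the uniform measure on $\Omega_N$.

The instantaneous current of the jumps is $j_i=\eta_0^i(1-\eta_1^i)p_i-\eta_1^i(1-\eta_0^i)q_i$. With $\chi(r)=r(1-r)$ and $\Psi(u)=E_{\nu_u}[A]$, its mean is
\begin{equation}\label{eq:ons}
g_i(u):=E_{\nu_u}[j_i]=\chi(u_i)\,\partial_i\Psi(u).
\end{equation}
This is the Onsager relation of \cite{TV}. It is proved in Appendix \ref{app}, where we also check that every polynomial $\Psi$ occurs. The total flux is
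\[
f_i(u)=a_iu_i+g_i(u).
\]

\subsection{Entropy solutions}
The Euler equations of the model are
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_xf(\rho)=0,\qquad \rho(0,\cdot)=\rho_0.
\end{equation}
Let $S_1(r)=r\log r+(1-r)\log(1-r)$ and
\[
S(u)=\sum_iS_1(u_i),\qquad Q^{\rm sl}(u)=\sum_ia_iS_1(u_i),\qquad Q^{\rm ex}(u)=\nabla S(u)\cdot g(u)-\Psi(u).
\]
These functions are continuous on $\U$. Since $S_1''=1/\chi$, relation \eqref{eq:ons} shows that $Q=Q^{\rm sl}+Q^{\rm ex}$ satisfies $\nabla Q=\nabla S\,Df$. Thus $S$ is a uniformly convex entropy with flux $Q$. We fix a time horizon $T>0$.

\begin{definition}[Entropy solution]
A measurable function $\rho:[0,T]\times\T\to\U$ is an \emph{entropy solution} of \eqref{eq:euler} if
\begin{itemize}
\item for every smooth $\varphi$ with compact support in $[0,T)\times\T$,
\[
\int_0^T\!\!\int_\T\{\rho\,\partial_t\varphi+f(\rho)\,\partial_x\varphi\}\,dx\,dt+\int_\T\rho_0\,\varphi(0,\cdot)\,dx=0;
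\]
\item for every smooth $\varphi\geq0$ with compact support in $(0,T)\times\T$,
\begin{equation}\label{eq:clausius}
\int_0^T\!\!\int_\T\{S(\rho)\,\partial_t\varphi+Q(\rho)\,\partial_x\varphi\}\,dx\,dt\geq0.
\end{equation}
\end{itemize}
\end{definition}

For a differentiable function $F$, we write $F(u|v)=F(u)-F(v)-DF(v)(u-v)$.

\begin{definition}[Rigid flux]\label{def:rigid}
The flux $f$ is \emph{rigid} if for every $v\in\U$ there are finitely many vectors $\ell_1,\ell_2,\ldots\in\R^n$ such that
\begin{enumerate}[(a)]
\item $\ell_k\cdot f(u)\geq\ell_k\cdot f(v)$ for every $k$ and every $u\in\U$ with $\ell_k\cdot u=\ell_k\cdot v$;
\item $\sum_k\ell_k\cdot f(u|v)<0$ for every $u\in\U\setminus\{v\}$.
\end{enumerate}
\end{definition}

For $n=1$, strictly convex and strictly concave fluxes are rigid. In our examples, the $\ell_k$ are the left eigenvectors of $Df(v)$.

\subsection{Statements of main results}
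Let $h^N$ be the continuous function obtained by bilinear interpolation from $h^N(k/N,x/N)=N^{-1}H(k,x)$, $k\in\N$, $x\in\Z$. We view it as an element of $C([0,T]\times\R;\R^n)$, with the topology of locally uniform convergence.

\begin{theorem}[Constraints on the current]\label{thm:constraint}
For any initial distributions $\mu_N$, the laws of $h^N$ are tight. Every limit point is concentrated on Lipschitz functions $h$ with the following property. For almost every $(t,x)$, the density $\rho=\partial_xh$ and the current $J=-\partial_th$ satisfy
\begin{equation}\label{eq:constraint}
\ell\cdot J\;\geq\;\min\{\ell\cdot f(u):\ u\in\U,\ \ell\cdot u=\ell\cdot\rho\}\qquad\text{for all }\ell\in\R^n.
\end{equation}
\end{theorem}

\begin{remark}
The usual one-block estimate only says that $(\rho,J)$ belongs to the convex hull of the graph of $f$. Applied to $\pm\ell$, \eqref{eq:constraint} says that $(\ell\cdot\rho,\ell\cdot J)$ belongs to the projection of the graph itself. In particular, the $i$-th Euler equation holds whenever $f_i$ depends only on $u_i$, with no convexity assumption.
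\end{remark}

Fix a sequence of integers $W=W_N\to\infty$ with $W_N\leq N^{1/4}$, and define the empirical density
\[
u^N(t,x)=\eta^{W}_{\lfloor Nx\rfloor}(\lfloor Nt\rfloor),\qquad (t,x)\in[0,T]\times\T.
\]
We say that $\mu_N$ has the profile $\rho_0$ if $N^{-1}\sum_x\varphi(x/N)\eta_x\to\int\varphi\rho_0$ in probability for every continuous $\varphi$.

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Assume that $f$ is rigid, and that $\mu_N$ has a measurable profile $\rho_0:\T\to\U$.
\begin{enumerate}[(i)]
\item The laws of $u^N$ are relatively compact for the norm topology of $L^1([0,T]\times\T)$.
\item Every limit point is concentrated on entropy solutions of \eqref{eq:euler}.
\item If $\mu_N$ is the product measure whose density at $x$ is the mean of $\rho_0$ over $[x/N,(x+1)/N]$, then in addition $\rho(t,\cdot)\to\rho_0$ in $L^1(\T)$ as $t\to0$, almost surely.
\end{enumerate}
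\end{theorem}

In (iii), $\rho$ is taken in its weakly continuous version. Since $W_N$ may grow arbitrarily slowly, statement (i) contains the two-block estimate.

\begin{theorem}[An open class of rigid models]\label{thm:class}
Let $n\geq2$, and assume that at every point of $\U$:
\begin{enumerate}[{\rm(C1)}]
\item for each $i$, the matrix $(\partial_i\partial_j\partial_k\Psi)_{j,k\neq i}$ is positive definite;
\item the Hessian of $g_1+\dots+g_n$ is negative definite.
\end{enumerate}
Then there is $\Delta_0$, locally uniform in $\Psi$, such that $f$ is strictly hyperbolic on $\U$ and rigid as soon as $|a_i-a_j|\geq\Delta_0$ for all $i\neq j$.

Conditions {\rm(C1)} and {\rm(C2)} hold for
\begin{equation}\label{eq:example}
\Psi(u)=\sigma+\delta\,\sigma\Big(\sigma^2+\sum_ju_j^2\Big),\qquad\sigma=\sum_ju_j,
\end{equation}
if $\delta>0$ is small enough. For such $\delta$, and $\Delta_0$ large enough, every characteristic field of this system is genuinely nonlinear, the system is not of Temple type, and for $n\geq3$ it is not rich.
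\end{theorem}

The gradient of $\Psi$ depends linearly on the rates. Theorem \ref{thm:class} therefore provides a non-empty open subset of the rates of a given, sufficiently large, range which satisfy \eqref{H}. In the example, every non-constant periodic simple wave breaks in finite time.

\begin{corollary}[Existence of solutions with large data]\label{cor:pde}
Let the polynomial $\Psi$ and the integers $a_i$ be as in Theorem \ref{thm:class}. For every measurable $\rho_0:\T\to\U$, the system
\[
\partial_t\rho_i+\partial_x\big\{a_i\rho_i+\rho_i(1-\rho_i)\,\partial_i\Psi(\rho)\big\}=0,\qquad1\leq i\leq n,
\]
has an entropy solution, defined for all $t\geq0$, which attains $\rho_0$ in $L^1$.
\end{corollary}

This follows from Lemma \ref{lem:poly} and Theorem \ref{thm:hydro}, by a diagonal extraction in $T$.

\section{Preliminary results}\label{sec:prelim}

Fix $R_0\geq\max(1,|a_1|,\dots,|a_n|)$ such that $p_i,q_i$ and $A$ depend only on the sites in $[-R_0,R_0]$. Let
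\[
\DD(\phi)=\sum_\alpha E_\nu\big[(\phi(\eta^\alpha)-\phi(\eta))^2\big].
\]
Since $\nu$ is invariant and the $p_i,q_i$ are positive, there is $c_0>0$ such that
\begin{equation}\label{eq:coercive}
-E_\nu[\phi\,L_N\phi]\geq c_0\,\DD(\phi).
\end{equation}
We use two standard facts on nearest-neighbour stirring in a segment of $w$ sites with a given number of particles. Uniformly in that number, its spectral gap is at least $cw^{-2}$ \cite{DSC93}. As there are at most $2^w$ states, its logarithmic Sobolev constant is then at least $cw^{-3}$ \cite[Corollary A.4]{DSC96}. Both bounds are stable under products.

\subsection{One-block estimate for the height}
In this section $\eps\in(0,1)$ is fixed, and the constants may depend on it. For $k\in\N$ and $x\in\T_N$, define
\begin{equation}\label{eq:residual}
\mathcal R^w(k,x)=H^w(k+1,x)-H^w(k,x)+f(\eta^w_x(k)),\qquad e^w(k,x)=\big(|\mathcal R^w(k,x)|-\eps\big)_+.
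\end{equation}

\begin{lemma}\label{lem:exp}
There are $c>0$ and $w_0$ such that, for $w_0\leq w\leq N/2$ and every finite set $\mathcal S\subset\N\times\T_N$,
\[
\log\E_\nu\Big[\exp\Big(cw^{-3}\sum_{(k,x)\in\mathcal S}e^w(k,x)\Big)\Big]\leq|\mathcal S|\,e^{-cw}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: decomposition.} The net number of jumps across $(y,y+1)$ during $(k,k+1)$ is the vector $\int_k^{k+1}\tau_yj(\eta(s))\,ds+M_{k,y}$, where $M_{k,y}$ is a martingale increment. Put $\bar M_{k,x}=w^{-1}\sum_{y=x}^{x+w-1}M_{k,y}$. Let $n_{k,x}$ be the number of jumps during $(k,k+1)$ across the two bonds at the ends of the block $[x,x+w-1]$.

During this time interval, $\eta^w_x$ changes by at most $n_{k,x}/w$. The sliding at time $k+1$ adds $-a_i\eta_x^{w,i}((k+1)-)+O(1/w)$ to the $i$-th component of $H^w(\cdot,x)$. Therefore
\[
|\mathcal R^w(k,x)|\leq\int_k^{k+1}V_x(\eta(s))\,ds+|\bar M_{k,x}|+\frac{C_1(1+n_{k,x})}w,\qquad
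V_x=\Big|\frac1w\sum_{y=x+R_0}^{x+w-1-R_0}\tau_yj-g(\eta_x^w)\Big|.
\]
Let $\mathcal B_x=\{V_x>\eps/4\}$, an event which depends only on the block. For $w$ large,
\begin{equation}\label{eq:split}
e^w(k,x)\leq C\int_k^{k+1}\one_{\mathcal B_x}(\eta(s))\,ds+Y_{k,x},\qquad
Y_{k,x}=\Big(|\bar M_{k,x}|+\frac{C_1n_{k,x}}w-\frac\eps2\Big)_+.
\end{equation}
By the Cauchy--Schwarz inequality, it suffices to treat these two terms separately. Write $\mathcal S_k=\{x:(k,x)\in\mathcal S\}$.

\medskip
\emph{Step 2: the time integral.} Let $\mathcal G_x$ be generated by the configuration outside the block and by the vector $\eta_x^w$. If $wu\in\Z^n$, then $\nu_u(\eta^w_x=u)\geq(w+1)^{-n}$. Under $\nu_u$, the bounded differences inequality shows that the average of the currents in $V_x$ is within $\eps/4$ of $g(u)$, except with probability $Ce^{-cw}$, uniformly in $u$. Hence $\nu(\mathcal B_x|\mathcal G_x)\leq e^{-cw}$ for $w$ large and a smaller $c$.

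Let $E_\nu[\phi^2]=1$ and $\bar\phi=E_\nu[\phi|\mathcal G_x]$. By the spectral gap,
\[
E_\nu[\one_{\mathcal B_x}\phi^2]\leq2E_\nu[\one_{\mathcal B_x}\bar\phi^2]+2E_\nu[(\phi-\bar\phi)^2]\leq2e^{-cw}+Cw^2\DD_x(\phi),
\]
where $\DD_x$ is the part of $\DD$ carried by the bonds of the block. A bond belongs to at most $w$ blocks. By \eqref{eq:coercive}, if $\gamma\leq c'w^{-3}$ with $c'$ small, then
\[
E_\nu\Big[\phi\Big(L_N+\gamma\sum_{x\in\mathcal S_k}\one_{\mathcal B_x}\Big)\phi\Big]\leq2\gamma\,|\mathcal S_k|\,e^{-cw}.
\]
The right-hand side thus bounds the logarithm of the $L^2(\nu)$ norm of the Feynman--Kac operator over the interval $(k,k+1)$. The slidings are isometries of $L^2(\nu)$. Multiplying the norms gives the required bound for the first term of \eqref{eq:split}.

\medskip
\emph{Step 3: the martingale.} For $\varsigma\in\{-1,1\}^n$, let $Z_x^\varsigma=\varsigma\cdot\bar M_{k,x}+C_1n_{k,x}/w$. This variable involves only the jumps across the $w+1$ bonds meeting the block. Let $\mathcal S'$ be a set of sites for which these sets of bonds are disjoint, and let $(\mathcal F_t)$ be the natural filtration. Distinct transitions have no common jump times, and their rates are bounded. The exponential martingale of the counting processes therefore gives, for $\theta\in(0,1]$ and any choice of signs,
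\[
\E\Big[\exp\Big(\theta w\sum_{x\in\mathcal S'}Z_x^{\varsigma_x}\Big)\Big|\mathcal F_k\Big]\leq\exp\big(|\mathcal S'|(C\theta^2w+C)\big).
\]
When $\theta w\geq1$ we have $e^{Y_{k,x}}\leq1+\sum_\varsigma e^{\theta w(Z_x^\varsigma-\eps/2)}$. Expand the product over $x\in\mathcal S'$, and take for $\theta$ a small multiple of $\eps$. We obtain
\[
\E\Big[\exp\sum_{x\in\mathcal S'}Y_{k,x}\Big|\mathcal F_k\Big]\leq\big(1+2^ne^{C\theta^2w+C-\theta w\eps/2}\big)^{|\mathcal S'|}\leq\exp(|\mathcal S'|e^{-cw}).
\]
The set $\mathcal S_k$ can be divided into $2w+1$ such sets. By H\"older's inequality, the conditional expectation of $\exp(\gamma\sum_{x\in\mathcal S_k}Y_{k,x})$ is at most $\exp(|\mathcal S_k|e^{-cw})$ for $\gamma\leq(2w+1)^{-1}$. Successive conditioning concludes the proof.
\end{proof}

Any probability measure on $\Omega_N$ satisfies $\mu_N\leq2^{nN}\nu$. Lemma \ref{lem:exp} and Jensen's inequality thus imply that, for any finite collection $\mathfrak S$ of finite sets,
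\begin{equation}\label{eq:max}
\E_{\mu_N}\Big[\max_{\mathcal S\in\mathfrak S}\sum_{\mathcal S}e^w\Big]\leq Cw^3\Big(N+\log|\mathfrak S|+e^{-cw}\max_{\mathcal S\in\mathfrak S}|\mathcal S|\Big).
\end{equation}
Take $w=W_N$ and a single set. As $\eps$ is arbitrary and $W^3=o(N)$, we get
\begin{equation}\label{eq:oneblock}
\E_{\mu_N}\Big[\sum_{k\leq TN}\sum_{x\in\T_N}|\mathcal R^{W}(k,x)|\Big]=o(N^2).
\end{equation}

\subsection{One-block estimate along paths}
Fix an integer $K\geq1$. For $k\geq m$, let
\[
\mathcal E_m(k,x)=\max\sum_{l=k-m}^{k-1}e^w(l,x_l),
\]
where the maximum is over the sequences of integers with $x_{k-1}=x$ and $|x_l-x_{l+1}|\leq K$. The next lemma says that, from most starting points, \emph{all} these paths see a small error.

\begin{lemma}\label{lem:paths}
There is $C=C(\eps,K,T)$ such that, for $w_0\leq w\leq N/2$ and $m\geq w^4$,
\[
\frac1{N^2}\sum_{m\leq k\leq TN}\ \sum_{x\in\T_N}\E_{\mu_N}\Big[\frac{\mathcal E_m(k,x)}m\Big]\leq C\Big(\frac1w+\frac{w^3m}N\Big).
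\]
\end{lemma}

\begin{proof}
The paths issued from $(k,x)$ remain in the box $[k-m,k-1]\times[x-Km,x+Km]$. Let $L=w^4$. To a path, associate the sequence of the integers $\lfloor x_l/(KL)\rfloor$ at the times $l=k-1,k-1-L,k-1-2L,\dots$ Consecutive terms differ by at most one, so there are at most $3^{m/L}$ such sequences. All the paths with a given sequence lie in a subset of the box with at most $3KLm$ points.

Let $\mathcal Z$ be a set of starting points whose boxes are disjoint in $\N\times\T_N$. Choose one of these subsets in each box, and apply \eqref{eq:max} to the collection of the resulting unions:
\[
\E_{\mu_N}\Big[\sum_{\mathcal Z}\mathcal E_m\Big]\leq Cw^3\Big(N+|\mathcal Z|\frac mL+|\mathcal Z|KLm\,e^{-cw}\Big)\leq Cw^3N+\frac{C|\mathcal Z|m}w.
\]
Each box meets at most $10Km^2$ others. All the starting points can therefore be divided into at most $11Km^2$ such sets $\mathcal Z$. Sum over these sets and divide by $N^2m$.
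\end{proof}

\section{Proof of Theorems \ref{thm:constraint} and \ref{thm:hydro}}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:constraint}}
Each component of $h^N$ is $1$-Lipschitz in space. For $k<k'$, the increment $|H^i(k',x)-H^i(k,x)|$ is at most $|a_i|(k'-k)$ plus the number of jumps across $(x,x+1)$. That number is dominated by a Poisson variable of mean $C(k'-k)$. Poisson tail bounds then show that the laws of $h^N$ are tight and that any limit $h$ is Lipschitz. Its density $\rho=\partial_xh$ takes values in $\U$, and $\rho$ and $J$ are periodic in space.

\medskip
\emph{Step 1: the climbing path.} Fix $\ell\in\R^n$, real numbers $\xi,j_*$ and an integer $K\geq1$ such that
\begin{equation}\label{eq:minorant}
\ell\cdot f(u)\geq j_*-K|\ell\cdot u-\xi|\qquad\text{for all }u\in\U.
\end{equation}
Let $G(k,x)=\ell\cdot H^w(k,x)-\xi x$. Its slope at $(k,x)$ is
\[
d=G(k,x)-G(k,x-1)=\ell\cdot\eta^w_x(k)-\xi.
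\]
By \eqref{eq:residual} and \eqref{eq:minorant},
\[
G(k+1,x)\leq G(k,x)+K|d|-j_*+|\ell|\,\big(\eps+e^w(k,x)\big).
\]
Set $x'=x+K$ if $d\geq0$, and $x'=x-K$ otherwise. The slopes at neighbouring sites differ by at most $|\ell|/w$, so that $G(k,x')\geq G(k,x)+K|d|-|\ell|K^2/w$. For $w\geq K^2/\eps$, this gives
\[
G(k+1,x)\leq G(k,x')-j_*+|\ell|\,\big(2\eps+e^w(k,x)\big).
\]
Iterating $m$ times backward from $(k,x)$, we obtain the deterministic inequality
\begin{equation}\label{eq:climb}
G(k,x)-\max_{|y-x|\leq Km}G(k-m,y)+mj_*\leq|\ell|\,\big(2\eps m+\mathcal E_m(k,x)\big).
\end{equation}

\medskip
\emph{Step 2: passage to the limit.} Put $\mathsf g(t,x)=\ell\cdot h(t,x)-\xi x$ and, for $t\geq r$,
\[
D_r(t,x)=\frac1r\Big\{\mathsf g(t,x)-\max_{|y-x|\leq Kr}\mathsf g(t-r,y)\Big\}+j_*.
\]
Take $m=\lfloor rN\rfloor$ in \eqref{eq:climb}, and let $N\to\infty$ with $w$, $r$ and $\eps$ fixed. Since $|H^w-H|\leq nw$, Lemma \ref{lem:paths} yields
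\[
E\Big[\int_r^T\!\!\int_0^1(D_r)_+\,dx\,dt\Big]\leq2|\ell|T\eps+C(\eps,K,T)\,|\ell|\Big(\frac1w+w^3r\Big).
\]
At every point where $h$ is differentiable, $D_r\to-\ell\cdot J-K|\ell\cdot\rho-\xi|+j_*$ as $r\to0$. Let $r\to0$ using Fatou's lemma, then $w\to\infty$, and finally $\eps\to0$. We conclude that, almost surely and almost everywhere,
\begin{equation}\label{eq:minorant2}
\ell\cdot J\geq j_*-K|\ell\cdot\rho-\xi|.
\end{equation}

\medskip
\emph{Step 3: conclusion.} Outside a single null set, \eqref{eq:minorant2} holds for all rational $(\ell,\xi,j_*)$ and all $K$ satisfying \eqref{eq:minorant}. Real parameters can be approximated by rational ones after an arbitrarily small decrease of $j_*$, so it holds for them too. Now fix a point outside the null set and a vector $\ell$. Let $\xi=\ell\cdot\rho$, and let $j_*$ be any number smaller than the minimum in \eqref{eq:constraint}. By compactness of $\U$, \eqref{eq:minorant} holds for $K$ large enough. Then \eqref{eq:minorant2} reads $\ell\cdot J\geq j_*$, which proves \eqref{eq:constraint}. \qed

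\subsection{Strong compactness}
From now on $f$ is rigid. The measures $\pi^N=\delta_{u^N(t,x)}(du)\,dx\,dt$ belong to a compact set. Along a subsequence, $(h^N,\pi^N)$ converges in law to a pair $(h,\pi_{t,x}(du)\,dx\,dt)$. Summation by parts against a test function, together with \eqref{eq:oneblock}, shows that almost surely and almost everywhere
\[
\rho=\int u\,\pi_{t,x}(du),\qquad J=\int f(u)\,\pi_{t,x}(du).
\]
Fix a point where these identities and \eqref{eq:constraint} hold. Let $\ell_1,\ell_2,\dots$ be the vectors of Definition \ref{def:rigid} for $v=\rho(t,x)$. By (a) and \eqref{eq:constraint}, we have $\ell_k\cdot J\geq\ell_k\cdot f(v)$ for each $k$. Hence
\[
0\leq\sum_k\ell_k\cdot(J-f(v))=\int\sum_k\ell_k\cdot f(u|v)\,\pi_{t,x}(du).
\]
By (b), this forces $\pi_{t,x}=\delta_v$.

In a Skorokhod representation, $u^N$ therefore converges weakly in $L^2$ to $\rho$, with convergence of the norms. So it converges strongly, which proves (i). Moreover $\partial_th=-f(\rho)$ and $h(0,x)=\int_0^x\rho_0$, so $\rho$ is a weak solution of \eqref{eq:euler}. It remains to prove \eqref{eq:clausius} and (iii).

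\subsection{Local equilibrium for the conditioned process}
Let $\PP^*$ be the limit of the laws of $u^N$ along a subsequence, to which we restrict $N$. Let $\bar\rho$ be a point of the support of $\PP^*$. We shall prove \eqref{eq:clausius} for $\bar\rho$.

Fix $\eps\in(0,1/4)$ and a smooth function $v:[0,T]\times\T\to[\eps,1-\eps]^n$ with $\|v-\bar\rho\|_{L^1}\leq C\eps$. In the rest of this section, the constants $C$ do not depend on $\eps$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$, and may depend on $\eps$ and $v$. Let
\[
\Q=\PP_{\mu_N}\big(\,\cdot\,\big|\,\|u^N-\bar\rho\|_{L^1}<\eps\big).
\]
The probability of the conditioning event is bounded away from zero, so $d\Q/d\PP_{\mu_N}=O(1)$.

Write $\Phi(a|b)=a\log(a/b)-a+b$. This function is jointly convex, and
\begin{equation}\label{eq:young}
a\log z\leq\Phi(a|b)+b(z-1)\qquad\text{for }z>0.
\end{equation}
By Girsanov's theorem for point processes \cite{Jac}, each exchange $\alpha$ has under $\Q$ a predictable intensity $\tilde c_\alpha$, and
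\begin{equation}\label{eq:girsanov}
\E_\Q\Big[\int_0^{TN}\sum_\alpha\Phi(\tilde c_\alpha|c_\alpha)\,dt\Big]\leq\Ent(\Q|\PP_{\mu_N})=O(1).
\end{equation}
Here $\Ent$ denotes the relative entropy.

Let $\mu_t$ be the law of $\eta(t)$ under $\Q$, and let $\mu_t^\Lambda$ be its marginal on an interval $\Lambda$. Put $\HH(\mu)=\sum\mu\log\mu$. An exchange $\alpha$ with both sites in $\Lambda$ maps the configuration $\zeta$ of $\Lambda$ to $\zeta^\alpha$. An exchange across an end of $\Lambda$ flips one occupation variable, and we denote the result by $\zeta^\alpha$ as well. With $\tilde r_\alpha(\zeta)=\E_\Q[\tilde c_\alpha|\eta_\Lambda(t)=\zeta]$, the forward equation gives, between integer times,
\begin{equation}\label{eq:forward}
\frac d{dt}\HH(\mu^\Lambda_t)=\sum_\alpha\sum_\zeta\mu_t^\Lambda(\zeta)\,\tilde r_\alpha(\zeta)\log\frac{\mu_t^\Lambda(\zeta^\alpha)}{\mu_t^\Lambda(\zeta)}.
\end{equation}
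If $\mu^\Lambda_t$ vanishes somewhere, one differentiates $\HH(\mu_t^\Lambda+\delta)$ instead, and lets $\delta\to0$ in the integrated upper bounds below.

Take first $\Lambda=\T_N$, and apply \eqref{eq:young} with $b=c_\alpha$ and with $z$ the square root of the ratio in \eqref{eq:forward}. The slidings preserve $\HH(\mu_t)$. From \eqref{eq:coercive} and \eqref{eq:girsanov} we get, for $s\leq t$,
\begin{equation}\label{eq:Htheorem}
\HH(\mu_t)-\HH(\mu_s)+2c_0\int_s^t\DD_{t'}\,dt'\leq O(1),\qquad\DD_t:=\DD\big(\sqrt{d\mu_t/d\nu}\big).
\end{equation}
In particular, $\int_0^{TN}\DD_t\,dt=O(N)$.

Let $\nu^v_t$ be the product measure with densities $v_x(t)=v(t/N,x/N)$. Set $\kappa(t)=\Ent(\mu_t|\nu_t^v)$ and $\eps'=\eps\log(1/\eps)$.

\begin{lemma}\label{lem:kappa}
We have
\[
\int_0^{TN}\kappa(t)\,dt+\sum_{1\leq k\leq TN}\kappa(k-)\leq(C\eps'+o(1))N^2.
\]
\end{lemma}

\begin{proof}
Cut $\T_N$ into blocks of length $W$ and a remainder of fewer than $W$ sites. Condition on the numbers of particles in each lane of each block, and on the configuration in the remainder. The variable on which we condition contributes a non-positive amount to $\HH(\mu_t)$. The mean relative entropy of the conditional law with respect to the uniform one is at most $CW^3\DD_t$, by the logarithmic Sobolev inequality. Finally, $\binom W{Wr}\geq e^{-WS_1(r)}/(W+1)$. Averaging over the translates of the partition, we find
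\[
\HH(\mu_t)\leq\sum_x\E_\Q[S(\eta^W_x(t))]+CW^3\DD_t+o(N).
\]
On the other hand,
\begin{equation}\label{eq:lognu}
\log\nu_t^v(\eta)=\sum_x\{S(v_x)+\nabla S(v_x)\cdot(\eta_x-v_x)\},
\end{equation}
and replacing $\eta_x$ by $\eta^W_x$ in this sum costs $O(W)$. Hence
\[
\kappa(t)\leq\sum_x\E_\Q[S(\eta^W_x(t)|v_x)]+CW^3\DD_t+o(N).
\]
Now $S(u|v_x)\leq C\log(1/\eps)|u-v_x|$, and $\E_\Q|\eta^W_x(t)-\eta^W_x(\lfloor t\rfloor)|=O(1/W)$. Also $\|u^N-v\|_{L^1}\leq C\eps$ under $\Q$. Since $W^3=o(N)$, the bound on the integral follows.

During $(k-1,k)$ the expected number of exchanges is $O(N)$, and each of them changes \eqref{eq:lognu} by $O(1/N)$. The variation of $v$ contributes $O(1)$. By \eqref{eq:Htheorem}, it follows that $\kappa(k-)\leq\kappa(t)+O(1)$ for $t\in(k-1,k)$. This bounds the sum.
\end{proof}

Let $R=2R_0+1$, and call $[y-R,y+R]$ the \emph{window} at $y$. Consider under $\mu_t$ the conditional law of the window, given the configuration on $(y+R,y+N/3]$. Let $\beta^+_t(y)$ be its mean total variation distance from $\nu_{v_y(t)}$. Define $\beta^-_t(y)$ in the same way with $[y-N/3,y-R)$, and let $\beta_t=\beta_t^++\beta_t^-$. By convexity, these distances can only decrease if we condition on fewer sites.

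\begin{lemma}\label{lem:beta}
We have $\sum_y\beta_t(y)\leq C\sqrt{N\kappa(t)}+O(1)$. Moreover, for every interval $\Lambda$ and for $\Lambda=\T_N$,
\begin{equation}\label{eq:endpoint}
\Big|\HH(\mu_t^\Lambda)-\sum_{x\in\Lambda}S(v_x(t))\Big|\leq\kappa(t)+C\log(1/\eps)\sqrt{N\kappa(t)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ range over an arc of length at most $N/3$, in a fixed class modulo $2R+1$. The windows are then disjoint. Together with the conditioning sets defining $\beta^+_t$, they lie in an arc of length less than $N$. Apply the chain rule for the relative entropy along this arc, from right to left. By convexity, the conditional relative entropies of the windows with respect to $\nu_t^v$ sum to at most $\kappa(t)$. On a window, $\nu^v_t$ is within $O(1/N)$ of $\nu_{v_y}$. The Pinsker and Cauchy--Schwarz inequalities give the first claim for $\beta_t^+$, and $\beta_t^-$ is treated symmetrically.

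For the second claim, write $\HH(\mu_t^\Lambda)$ as a relative entropy, which lies in $[0,\kappa(t)]$, plus the mean of the terms of \eqref{eq:lognu} with $x\in\Lambda$. Superadditivity and Pinsker's inequality give $\sum_x|\E_\Q\eta_x(t)-v_x|\leq C\sqrt{N\kappa(t)}$. Since $|\nabla S(v_x)|\leq C\log(1/\eps)$, this proves \eqref{eq:endpoint}.
\end{proof}

\subsection{The entropy inequality}
The next lemma identifies the flux of entropy through the ends of an interval.

\begin{lemma}\label{lem:balance}
Let $\Lambda=[y,z]$ with $10R\leq z-y\leq N/4$, and let $\bar\beta_t=\beta_t(y)+\beta_t(z)$. Between integer times,
\begin{equation}\label{eq:jumpflux}
\frac d{dt}\HH(\mu_t^\Lambda)\leq Q^{\rm ex}(v_y)-Q^{\rm ex}(v_z)+C\log(1/\eps)\,\bar\beta_t+\vartheta(t),
\end{equation}
where $\vartheta\geq0$ and $\int_0^{TN}\vartheta\,dt=O(\sqrt N)$ uniformly in $\Lambda$. At integer times,
\begin{equation}\label{eq:slideflux}
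\HH(\mu_k^\Lambda)-\HH(\mu_{k-}^\Lambda)\leq Q^{\rm sl}(v_y)-Q^{\rm sl}(v_z)+C\bar\beta_{k-}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: comparison with reservoirs.} Let $E^{\rm ext}$ denote the average over the sites outside $\Lambda$, distributed according to $\nu_{v_y}$ on the left and to $\nu_{v_z}$ on the right. Put
\[
r^0_\alpha(\zeta)=E^{\rm ext}[c_\alpha],\qquad \bar r_\alpha(\zeta)=\E_\Q[c_\alpha|\eta_\Lambda(t)=\zeta].
\]
For the flip of lane $i$ at the end $x\in\{y,z\}$, let $\lambda_\alpha(\zeta)=S_1'(v_x^i)(1-2\zeta_x^i)$. For the exchanges inside $\Lambda$, let $\lambda_\alpha=0$. In both cases $\lambda_\alpha(\zeta^\alpha)=-\lambda_\alpha(\zeta)$.

Multiply the ratio in \eqref{eq:forward} by $e^{-\lambda_\alpha}$, apply \eqref{eq:young} with $b=r_\alpha^0$, and change variables from $\zeta$ to $\zeta^\alpha$. With $E$ the expectation under $\mu^\Lambda_t$, we get
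\begin{equation}\label{eq:three}
\frac d{dt}\HH(\mu_t^\Lambda)\leq\sum_\alpha E\,\Phi(\tilde r_\alpha|r^0_\alpha)+\sum_\alpha E[\tilde r_\alpha\lambda_\alpha]
+\sum_\alpha E\big[r^0_\alpha(\zeta^\alpha)e^{\lambda_\alpha(\zeta)}-r^0_\alpha(\zeta)\big].
\end{equation}

\medskip
\emph{Step 2: the last sum.} For $\alpha=(x,i)$, we claim that
\[
r^0_\alpha(\zeta^\alpha)e^{\lambda_\alpha(\zeta)}-r^0_\alpha(\zeta)=E^{\rm ext}\big[(\eta^i_{x+1}-\eta^i_x)\,\tau_xb_i\big].
\]
Inside $\Lambda$ this is \eqref{eq:div}. Consider $x=y-1$. Write $\mathsf v=v_y^i$, and let $\bar p,\bar q$ be the $E^{\rm ext}$ averages of $\tau_xp_i,\tau_xq_i$. If $\zeta_y^i=1$, the left-hand side equals
\[
\mathsf v\bar p\,\frac{1-\mathsf v}{\mathsf v}-(1-\mathsf v)\bar q=(1-\mathsf v)(\bar p-\bar q).
\]
If $\zeta^i_y=0$, it equals $-\mathsf v(\bar p-\bar q)$. Both values agree with the claim, and the right end is similar.

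By \eqref{H}, the last sum in \eqref{eq:three} therefore telescopes to $E\,E^{\rm ext}[\tau_{z+1}A-\tau_{y-1}A]$. This is within $C\bar\beta_t$ of $\Psi(v_z)-\Psi(v_y)$.

\medskip
\emph{Step 3: the first two sums.} We have $r^0_\alpha=\bar r_\alpha=c_\alpha$, except for a bounded number of transitions near the ends. The rates of these exceptional transitions depend only on one of the two windows. Given the configuration in $\Lambda$, the part of that window lying outside $\Lambda$ has a law at mean distance at most $2\bar\beta_t$ from the product law. Thus $E|\bar r_\alpha-r^0_\alpha|\leq C\bar\beta_t$.

Furthermore $\bar r_\alpha\leq Cr^0_\alpha/\eps$. Distinguishing the cases $\bar r_\alpha\leq r^0_\alpha$ and $\bar r_\alpha>r^0_\alpha$, we deduce that
\[
\Phi(\tilde r_\alpha|r_\alpha^0)\leq\Phi(\tilde r_\alpha|\bar r_\alpha)+C\log(1/\eps)\big(|\tilde r_\alpha-\bar r_\alpha|+|\bar r_\alpha-r^0_\alpha|\big).
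\]
In the second sum, replace $\tilde r_\alpha$ by $\bar r_\alpha$. It becomes
\[
\nabla S(v_y)\cdot\E_\Q[\tau_{y-1}j]-\nabla S(v_z)\cdot\E_\Q[\tau_zj],
\]
and the two expectations are within $C\bar\beta_t$ of $g(v_y)$ and $g(v_z)$. By Jensen's inequality, \eqref{eq:jumpflux} thus holds with
\[
\vartheta=\sum_\alpha\E_\Q\Phi(\tilde c_\alpha|c_\alpha)+C\log(1/\eps)\sum_{\alpha\text{ exceptional}}\E_\Q|\tilde c_\alpha-c_\alpha|.
\]
Inequality \eqref{eq:young} with $z=e^{\pm\theta}$ gives $|a-b|\leq\theta^{-1}\Phi(a|b)+\theta b$ for $\theta\leq1$. Take $\theta=N^{-1/2}$ and use \eqref{eq:girsanov} to bound $\int\vartheta$.

\medskip
\emph{Step 4: sliding.} The measure $\mu_k^\Lambda$ is the marginal of $\mu_{k-}$ on the set $\Lambda'$ formed by the intervals $[y-a_i,z-a_i]$ of the lanes $i$. Each of $\Lambda$ and $\Lambda'$ consists of the core $(y+R,z-R)$, of a part of the left window, and of a part of the right window. Apply the chain rule for $\HH$ to these three pieces, in this order.

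The core gives the same term for both sets. On a fixed finite space, $\HH$ is H\"older continuous with exponent $1/2$. Hence, up to an error $C\bar\beta_{k-}^{1/2}$, each variable of lane $i$ contributes $S_1(v_y^i)$ in the left window and $S_1(v_z^i)$ in the right one. Compared with $\Lambda$, the set $\Lambda'$ has $a_i$ more variables of lane $i$ on the left and $a_i$ fewer on the right. This proves \eqref{eq:slideflux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro} (ii)]
For macroscopic times $0<s<t<T$ and positions with $0<z-y<1/5$, define
\[
\Pi_v(s,t,y,z)=\int_y^z\{S(v(t,x))-S(v(s,x))\}\,dx+\int_s^t\{Q(v(t',z))-Q(v(t',y))\}\,dt'.
\]
Let $\omega\geq0$ be a bounded function of $(s,t,y,z)$, with compact support in this range. Integrate Lemma \ref{lem:balance} over $[Ns,Nt]$, with $\Lambda=[\lfloor Ny\rfloor,\lfloor Nz\rfloor]$, and use \eqref{eq:endpoint} at the initial and final times. Then divide by $N$ and integrate against $\omega$. The error terms are controlled by Lemmas \ref{lem:kappa} and \ref{lem:beta} and by Jensen's inequality. In the limit $N\to\infty$ we obtain
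\[
\int\omega\,\Pi_v\leq C(\omega)\log(1/\eps)\,(\eps')^{1/4}.
\]
As $\eps\to0$, the right-hand side vanishes and $v\to\bar\rho$ in $L^1$. Since $S$ and $Q$ are bounded and continuous, $\int\omega\,\Pi_{\bar\rho}\leq0$.

Given a test function $\varphi\geq0$, choose
\[
\omega=\theta^{-4}\,\varphi(s,y)\,\one\{t-s\in[\theta,2\theta],\ z-y\in[\theta,2\theta]\}.
\]
After a change of variables, $\int\omega\,\Pi_{\bar\rho}$ is seen to converge as $\theta\to0$ to
\[
-\frac94\iint\{S(\bar\rho)\,\partial_t\varphi+Q(\bar\rho)\,\partial_x\varphi\}\,dx\,dt.
\]
Hence \eqref{eq:clausius} holds for every $\bar\rho$ in the support of $\PP^*$, and so $\PP^*$-almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro} (iii)]
Under $\mu_N$, the variable $\log\mu_N(\eta)$ is a sum of $nN$ independent terms with uniformly bounded variances. By Jensen's inequality its mean is at most $N\int S(\rho_0)$. Since $\mu_0\leq O(1)\mu_N$, it follows that
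\[
\HH(\mu_0)\leq\E_\Q[\log\mu_N(\eta(0))]+O(1)\leq N\int S(\rho_0)\,dx+O(\sqrt N).
\]
Combine this with \eqref{eq:Htheorem} and with \eqref{eq:endpoint} for $\Lambda=\T_N$. Average over $t$ in an arbitrary interval, and let $N\to\infty$ and $\eps\to0$. We get $\int S(\bar\rho(t))\leq\int S(\rho_0)$ for almost every $t$. By lower semicontinuity, this holds for every $t<T$ for the weakly continuous version, which tends weakly to $\rho_0$ as $t\to0$. The uniform convexity of $S$ then gives strong convergence.
\end{proof}

\section{The case of well separated lanes}\label{sec:class}

In this section we prove Theorem \ref{thm:class}. Let $\Delta=\min_{i\neq j}|a_i-a_j|$. The constants depend only on $\Psi$ and $n$, locally uniformly in $\Psi$. Fix $v\in\U$, and write $\chi_i=\chi(v_i)$.

\medskip
\emph{Step 1: eigenvectors.} We have $Df(v)=\operatorname{diag}(a)+Dg(v)$. For $\Delta$ large, Gershgorin's theorem gives exactly one eigenvalue $\lambda_i$ within a bounded distance of each $a_i$. These eigenvalues are real and distinct.

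Let $B_i$ be the matrix $Df(v)$ with its $i$-th row and column removed. Then $\lambda_i-B_i$ is invertible, with an inverse of norm at most $C/\Delta$. The left eigenvector can therefore be normalised as $\ell_i=e_i+m_i$, where $m_i$ has no $i$-th component and solves
\[
m_i(\lambda_i-B_i)=(\partial_jg_i(v))_{j\neq i}=\chi_i\,(\partial_i\partial_j\Psi(v))_{j\neq i}.
\]
Consequently
\begin{equation}\label{eq:tilt}
|m_i|\leq C\chi_i/\Delta.
\end{equation}
The factor $\chi_i$ will make the estimates uniform up to the boundary of $\U$.

\medskip
\emph{Step 2: condition (a).} Let $u\in\U$ and $d=u-v$, with $\ell_i\cdot d=0$. Let $d'$ be $d$ with its $i$-th component set to zero. Then $v+d'\in\U$, and $|d_i|\leq C\chi_i|d'|/\Delta$ by \eqref{eq:tilt}. Since $\ell_i$ is a left eigenvector, $\ell_i\cdot Df(v)d=0$, and so
\[
\ell_i\cdot(f(u)-f(v))=g_i(u|v)+m_i\cdot g(u|v).
\]
By Taylor's formula, $|g_i(u|v)-g_i(v+d'|v)|\leq C|d_i|\,|d|$. By \eqref{eq:ons} and (C1),
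\[
g_i(v+d'|v)=\chi_i\,(\partial_i\Psi)(v+d'|v)\geq c\,\chi_i|d'|^2.
\]
Altogether, $\ell_i\cdot(f(u)-f(v))\geq\chi_i(c-C/\Delta)|d'|^2$. This is non-negative for $\Delta$ large.

\medskip
\emph{Step 3: condition (b).} By (C2) and \eqref{eq:tilt}, for all $u\in\U$,
\[
\sum_i\ell_i\cdot f(u|v)=\sum_ig_i(u|v)+\sum_im_i\cdot g(u|v)\leq-(c-C/\Delta)|u-v|^2.
\]
Thus $f$ is rigid for $\Delta$ large.

\medskip
\emph{Step 4: the example.} For \eqref{eq:example} and $j,k\neq i$, we have
\[
\partial_i\partial_j\partial_k\Psi=\delta\,(6+2\cdot\one\{j=k\}),
\]
which gives (C1). Moreover $g_i=\chi(u_i)+O(\delta)$ in $C^2$, which gives (C2) for small $\delta$.

Let $r_j=e_j+O(1/\Delta)$ be the right eigenvectors, and let $\Gamma^i_{jk}=\ell_i\cdot D^2f(r_j,r_k)$. Then $\Gamma^i_{ii}=-2+O(\delta)+O(1/\Delta)$, so every field is genuinely nonlinear. For $j,k\neq i$, the vectors $r_j$ and $r_k$ are orthogonal to $\ell_i$. The estimates of Step 2 give
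\[
\Gamma^i_{jk}=\chi_i\,\big(\partial_i\partial_j\partial_k\Psi+O(1/\Delta)\big),
\]
which is positive in the interior of $\U$ for $\Delta$ large.

In a Temple system, $\ell_i\cdot f$ is constant on the characteristic hyperplanes, so that $\Gamma^i_{jj}=0$ for $j\neq i$. Our system is therefore not of this type. Next, differentiating $Df\,r_j=\lambda_jr_j$ along $r_k$ gives $\Gamma^i_{jk}=(\lambda_j-\lambda_i)\,\ell_i\cdot(Dr_j)r_k$. Hence, for distinct $i,j,k$,
\[
\ell_i\cdot[r_j,r_k]=\Gamma^i_{jk}\Big(\frac1{\lambda_k-\lambda_i}-\frac1{\lambda_j-\lambda_i}\Big)\neq0.
\]
By the Frobenius criterion, when $n\geq3$ no function has a non-vanishing gradient parallel to $\ell_i$. The system has no Riemann coordinates, and so it is not rich. \qed

\appendix
\section{Admissible fluxes}\label{app}

\begin{lemma}\label{lem:poly}
Under \eqref{H}, we have $E_{\nu_u}[b_i]=\partial_i\Psi(u)$, and \eqref{eq:ons} holds. Conversely, up to an additive constant, every polynomial on $\R^n$ is the function $\Psi$ of a model satisfying \eqref{H}.
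\end{lemma}

\begin{proof}
Let $u$ be interior to $\U$ and $\theta$ small. On the finitely many sites involved, integrate \eqref{H} against the product measure with density $u+\theta xe_i$ at site $x$. Since $b_k$ does not depend on $\eta_0^k,\eta_1^k$, the left-hand side gives $\theta E_{\nu_u}[b_i]+O(\theta^2)$. The right-hand side gives $\theta\,\partial_i\Psi(u)+O(\theta^2)$. This proves the first identity. Relation \eqref{eq:ons} follows, because $E_{\nu_u}[j_i]=\chi(u_i)E_{\nu_u}[b_i]$.

For the converse, it is enough by linearity to find the $b_i$ for a monomial $u_{i_1}\cdots u_{i_d}$. Let
\[
A_0=\prod_{k=1}^d\eta^{i_k}_{2k},\qquad B_k=\prod_{l<k}\eta^{i_l}_{2l+1}\prod_{l>k}\eta^{i_l}_{2l},\qquad b_i=\sum_{k:\,i_k=i}\tau_{-2k}B_k.
\]
The functions $b_i$ do not depend on the sites $0$ and $1$. Shifting one factor at a time gives $\tau_1A_0-A_0=\sum_kF_k$, with $F_k=(\eta^{i_k}_{2k+1}-\eta^{i_k}_{2k})B_k$. The left-hand side of \eqref{H} equals $\sum_k\tau_{-2k}F_k$. Each difference $\tau_{-2k}F_k-F_k$ is of the form $\tau_1A'-A'$ with $A'$ local, so \eqref{H} holds. Moreover, $E_{\nu_u}[b_i]$ is the $i$-th derivative of the monomial. It remains to take for $q_i$ a large constant, and to set $p_i=q_i+b_i$.
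\end{proof}

\end{document}
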